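\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Zhat{\widehat{\Z}}
\def\calO{\mathcal{O}}
\def\calC{\mathcal{C}}
\def\calY{\mathcal{Y}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\PSL{{\rm PSL}}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\sset{\subseteq}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Torsion-free subgroups of least index in $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nahm asked for the least index $t(n)$ of a torsion-free subgroup of
$\SL_n(\Z)$ when $n\geq3$.  We show that $t(3)=192$, and that
$1.98^{n^2}<t(n)<2^{n^2+n}$ for all large $n$.  Among subgroups of
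level prime to $3$ the least index is $2^{n^2+o(n^2)}$.  The main step
is an asymptotically sharp criterion for an open subgroup of
$\SL_n(\Z_2)$ to contain an involution.
\end{abstract}

\maketitle

\noindent
Write $t(n)$ for the least index of a torsion-free subgroup of
$\SL_n(\Z)$.  It is classical that $t(2)=12$.  The problem of finding
$t(n)$ for $n\geq3$ was raised by Nahm and recorded by Soul\'e
\cite[\S6.6]{Soule}.  The bounds given there go back to Minkowski
\cite{Minkowski}.  The principal congruence subgroup of level $3$ is
torsion-free and has index about $3^{n^2}$.  In the other direction,
$t(n)$ is divisible by the least common multiple of the orders of the
finite subgroups.  This number is $24$ when $n=3$, and only
$2^{O(n\log n)}$ in general.  We know of no better lower bound in the
literature.  Gelander and Slutsky \cite{GS} studied the analogous
problem for varying lattices in a fixed Lie group, and their lower
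bounds also come from finite subgroups.

Here we answer Nahm's question for $n=3$, where $t(3)=192$
(theorem~\ref{thm-192}), and for large $n$ we determine $\log t(n)$ to
within one percent.  Precisely,
\[
3^{5n^2/8-o(n^2)}\leq t(n)<2^{n^2+n},
\qquad\hbox{where }3^{5/8}=1.987\ldots
\]
(proposition~\ref{prop-upper} and theorem~\ref{thm-main}).  For
subgroups of level prime to $3$ the lower bound improves to
$2^{n^2-o(n^2)}$, matching the upper bound.  We expect this to hold for
all levels, but have not proved it, and the exact value of $t(n)$ for
$n\geq4$ remains open.

Thus finite subgroups account for almost none of the cost of removing
torsion.  Two other facts account for it.  One is that a subgroup of
index appreciably below $2^{n^2/2}$ contains a conjugate of
$\SL_N(\Z)$ with $N$ large (theorem~\ref{thm-blocks}); this uses the
classification of finite simple groups.  The other is that an open
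subgroup of $\SL_n(\Z_2)$ of index appreciably below $2^{n^2}$ contains
an involution (theorem~\ref{thm-local}).  The second fact applies even
to pro-$2$ groups, and its proof uses only Fourier analysis and
counting.

\section{Congruence subgroups}
\label{sec-background}

\noindent
We begin by translating the problem into one about profinite groups.
We always take $n\geq3$, and regard $\SL_N$ for $N\leq n$ as the upper
left block of $\SL_n$.  By the {\it rank} of a group element $g$ we
mean the rank of the matrix $g-1$.

Let $\Gamma\sset\SL_n(\Z)$ have finite index, and let $K$ be its
closure in $\SL_n(\Zhat)=\prod_p\SL_n(\Z_p)$.  By the congruence
subgroup theorem \cite{BLS}\cite{Mennicke}, $K$ is an open subgroup of
the same index, and $\Gamma=K\cap\SL_n(\Z)$.  We write $K_p$ for the
intersection of $K$ with the factor $\SL_n(\Z_p)$, and $K^a$ for its
intersection with the product of the factors with $p\nmid a$.  The
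indices of these intersections are at most that of $\Gamma$.  To say
that $\Gamma$ has level prime to $3$ is to say that $K_3=\SL_n(\Z_3)$.

\begin{lemma}
\label{lem-global}
If $K$ contains an $\SL_n(\Zhat)$-conjugate of $\gamma\in\SL_n(\Z)$,
then $\Gamma$ contains a conjugate of $\gamma$.
\end{lemma}

\begin{proof}
Suppose $h\gamma h^{-1}\in K$.  As $\SL_n(\Z)$ is dense, $h=kh'$ with
$k\in K$ and $h'\in\SL_n(\Z)$.  Then $h'\gamma h'^{-1}$ lies in
$K\cap\SL_n(\Z)$.
\end{proof}

\begin{lemma}
\label{lem-integral}
An element of $\SL_n(\Z_p)$ of order $p$ and rank at most $r<n/2$ is
conjugate in $\SL_n(\Z_p)$ to an element of $\SL_{2r}(\Z)$.
\end{lemma}

\begin{proof}
Every lattice over $\Z_p[\Z/p]$ is a sum of copies of $\Z_p$,
$\Z_p[\zeta_p]$ and $\Z_p[\Z/p]$ \cite[Thm.~2.6]{HR}.  These are all
defined over $\Z$, and in our case the nontrivial summands have total
rank at most $2r$.  Rescaling a trivial summand makes the determinant
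of the conjugating matrix equal to $1$.
\end{proof}

The upper bound comes from the direct generalization of the classical
group $\Gamma_1(4)$.  The argument is simple and may well be known.

\begin{prop}
\label{prop-upper}
The elements of $\SL_n(\Z)$ that are upper unitriangular modulo $4$
form a torsion-free subgroup of index less than $2^{n^2+n}$.
\end{prop}

\begin{proof}
The index is less than $4^{n^2}/4^{n(n-1)/2}$.  An element of odd order
would be trivial mod~$4$, hence trivial by Minkowski's lemma.  So
suppose $1+T$ lies in the group and has square $1$, which is to say
$T^2=-2T$.  If $T$ has an odd entry $T_{ij}$, choose one with $j-i$
minimal.  Each product $T_{ik}T_{kj}$ is divisible by $4$: both factors
are even if $i<k<j$, and otherwise one of them is divisible by $4$.
This contradicts $T^2=-2T$.  Therefore $-T/2$ is an integral idempotent.
It is nilpotent mod~$2$, so it vanishes.
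\end{proof}

\section{Block subgroups}
\label{sec-blocks}

\noindent
A classical theorem of Jordan and Bochert says that a subgroup of small
index in a symmetric group contains a large alternating group.  This
section contains an analogue for $\SL_n$.  We need two facts about
finite groups.

\begin{lemma}
\label{lem-irreducible}
For $a\geq10$, an irreducible proper subgroup of $\SL_a(\F_p)$ has index
at least $p^{\binom a2-4a}$.
\end{lemma}

\begin{proof}
We may suppose the subgroup is maximal.  By Liebeck
\cite[Thm.~4.1]{Liebeck}, its image in $\PSL_a(\F_p)$ has order less
than $p^{3a}$, or is an alternating or symmetric group of degree at
most $a+2$, or lies in one of Aschbacher's geometric classes.  Over a
prime field an irreducible geometric subgroup preserves a direct sum
decomposition, an extension field structure, a tensor decomposition or
a nondegenerate form up to scalars, or else normalizes a group of
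extraspecial type \cite[Table~3.5.A]{KL}.  In every case the order is
at most $p^{a^2/2+3a}$.  Now use $|\SL_a(\F_p)|\geq p^{a^2-2}$.
\end{proof}

\begin{lemma}
\label{lem-layers}
Let $a\geq3$.  A proper subgroup of $\SL_a(\Z/p^k)$ that maps onto
$\SL_a(\F_p)$ has index at least $p^{a^2-2}$.  A nontrivial quotient of
$\SL_a(\Z/p^k)$ maps onto $\PSL_a(\F_p)$, so has order at least
$p^{a^2-3}$.
\end{lemma}

\begin{proof}
Such a subgroup meets some layer $\mathfrak{sl}_a(\F_p)$ of the
congruence filtration in a proper $\SL_a(\F_p)$-submodule, and every
proper submodule consists of scalars.  The second claim holds because
$\SL_a(\Z/p^k)$ is perfect, with $\PSL_a(\F_p)$ as its only nonabelian
composition factor.
\end{proof}

We will also use Ribet's lemma \cite[Lemma~5.2.2]{Ribet}: a proper
subgroup of a finite product of finite perfect groups has proper image
in one factor or in the product of two factors.

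\begin{theorem}
\label{thm-blocks}
Let $R$ be the product of the rings $\Z_p$ over a set of primes whose
least member is $q$, and let $K\sset\SL_n(R)$ be an open subgroup of
index $m$.  Then $K$ contains a conjugate of a block diagonal group
$\prod_i\SL_{n_i}(R)$, where $\sum n_i=n$ and
\[
\sum_{i<j}n_in_j\leq\log_qm+4n.
\]
In particular, if $N=\max n_i$ then both $n(n-N)/2$ and $N(n-N)$ are at
most $\log_qm+4n$.
\end{theorem}

\begin{proof}
Call a conjugate $L$ of $\prod\SL_{n_i}(R)$ a {\it block subgroup}, and
define $w(L)$ as the sum of $\binom{n_i}2-4n_i$ over the blocks with
$n_i>1$.  To {\it delete} a block means to replace it by blocks of
size~$1$.  We claim that if $L\not\sset K$ then there is a block
subgroup $L'\subsetneq L$, and a subgroup $M\sset L$ containing $L'$
and $K\cap L$, with $[L:M]\geq q^{w(L)-w(L')}$.  It follows that
\[
[L:K\cap L]\geq q^{w(L)-w(L')}\,[L':K\cap L'].
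\]
Starting from $\SL_n(R)$ and iterating, we reach a block subgroup
inside $K$ with $\log_qm\geq\binom n2-4n-\sum\binom{n_i}2$, as desired.

If $L$ has a block of size between $2$ and $9$, then deleting it does
not decrease $w$, and we take $M=L$.  Otherwise we reduce modulo the
level of $K$ and apply Ribet's lemma to the factors
$\SL_{n_i}(\Z/p^k)$ of $L$.

Suppose first that $K\cap L$ has proper image in a factor
$\SL_a(\Z/p^k)$.  If this image preserves a subspace of $\F_p^a$ of
dimension $b\neq0,a$, let $M$ be the stabilizer of the subspace.  It
has index at least $p^{b(a-b)}$, and contains a group $L'$ got by
splitting the block into blocks of sizes $b$ and $a-b$.  If there is no
such subspace, then the image has index at least $p^{\binom a2-4a}$ by
lemmas~\ref{lem-irreducible} and~\ref{lem-layers}.  We take $M$ to be
its preimage, and delete the block.

The other possibility is that $K\cap L$ maps onto every factor but has
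proper image in a product of two, of sizes $a\geq b$.  By Goursat's
lemma the index of this image is the order of a common nontrivial
quotient.  So it is at least $q^{a^2-3}\geq q^{\binom a2+\binom b2}$.
We take $M$ to be the preimage, and delete the one or two blocks
involved.
\end{proof}

\begin{remark}
Fix an odd prime $\ell$.  The theorem shows that a subgroup of
$\SL_n(\Z)$ with no element of order $\ell$ has index at least
$2^{n^2/2-O(n)}$.  This is sharp, as one sees from the matrices that
are upper unitriangular mod~$2$.
\end{remark}

\section{Fixed vectors of unipotent groups}
\label{sec-fixed}

\noindent
In this section and the next we fix a prime $p$ and a primitive $p$th
root of unity $\zeta$.  We set $\calO=\Z_p[\zeta]$, $\pi=1-\zeta$ and
$V=\calO^n$, and write $F$ for the fraction field of $\calO$, with
$|\pi|=1/p$.  Only $p=2$ and $p=3$ will be needed.  We fix an additive
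character $\psi$ of $F$ that is trivial on $\calO$ but not on
$\pi^{-1}\calO$.  It identifies $F/\calO$ with the character group of
$\calO$.

The next lemma says that a representation of small dimension has many
vectors fixed by a thin rectangle of unipotent matrices.  Its proof
expands the representation one row at a time, as in the Fourier
expansion of cusp forms due to Piatetski-Shapiro and Shalika
\cite{Shalika}.

\begin{lemma}
\label{lem-fixed}
Let $2\leq D<n$, and let $Z$ be the group of matrices $1+T$ with $T$
supported in the first $D-1$ rows and the last $n-D$ columns.  If
$\rho$ is a continuous complex representation of $\SL_n(\calO)$ of
finite dimension $m$, then
\[
\dim\rho^Z\geq2^{-n}B^{-D}m,\qquad\hbox{where }B=(2m)^{2/(n-1)}.
\]
\end{lemma}

\begin{proof}
Let $U_i$ be the group of upper unitriangular matrices that agree with
the identity outside row $i$.  For $c_1,\dots,c_i\in F/\calO$, let
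$\rho(c_1,\dots,c_i)$ be the subspace on which $U_1\cdots U_i$ acts by
the character $u\mapsto\psi(\sum_jc_ju_{j,j+1})$.  Setting $t=n-i-1$,
this subspace is stable under $U_{i+1}$ and the lower right block
$\SL_t(\calO)$.  It is the sum of $U_{i+1}$-eigenspaces, which are
indexed by $\eta\in(F/\calO)^t$ and permuted by $\SL_t(\calO)$.  The
eigenspace for $\eta=(c,0,\dots,0)$ is $\rho(c_1,\dots,c_i,c)$.

Define the {\it size} of $\eta$ as the cardinality of $\calO\eta$, and
write $N_j$ for the size of $c_j$.  There are $N^t(1-p^{-t})$ vectors
of each size $N>1$, and they form a single orbit if $t\geq2$.  It
follows that every sequence with $\rho(c_1,\dots,c_i)\neq0$ extends to
one with $\rho(c_1,\dots,c_{n-1})\neq0$.  Since
$\prod_{t\geq2}(1-p^{-t})>\frac12$, it also follows that then
\[
2m\geq\prod_{j\leq n-2}N_j^{n-j}.
\]
Let $\theta$ be the automorphism of $\SL_n(\calO)$ given by inverse
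transpose followed by reversal of the basis.  It preserves the upper
unitriangular group and reverses the sequence $N_j$.  Applying the
inequality to $\rho\circ\theta$ gives $2m\geq\prod_{j\geq2}N_j^j$.
Multiplying the two inequalities, we find
\begin{equation}
\label{eq-B}
N_1\cdots N_i\leq B\qquad\hbox{whenever }\rho(c_1,\dots,c_i)\neq0.
\end{equation}

Using $\theta$ again, we may replace $Z$ by the group $Z'$ supported in
the first $n-D$ rows and last $D-1$ columns.  We claim that for
$i\leq n-D$, the $Z'$-fixed vectors make up a proportion at least
\[
2^{-(n-D-i)}(N_1\cdots N_i/B)^D
\]
of the dimension of any nonzero $\rho(c_1,\dots,c_i)$.  The case $i=0$
is the lemma.  When $i=n-D$ the group $Z'$ acts trivially, and the
claim follows from \eqref{eq-B}.

For smaller $i$ we use descending induction.  Now $t\geq D$; set
$s=\max(1,t-D)$, and call $\eta$ admissible if it is supported in its
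first $s$ coordinates.  An admissible $\eta$ is carried to the form
$(c,0,\dots,0)$ by the group $\SL_s(\calO)$ acting on these
coordinates, and this group normalizes $Z'$.  So the inductive
hypothesis applies to the $\eta$-eigenspace.  The eigenspaces for the
vectors of size $N$ all have the same dimension, and a proportion at
least $\frac12N^{-D}$ of these vectors are admissible.  The claim
follows.
\end{proof}

\section{Construction of $p$-adic torsion}
\label{sec-local}

\noindent
This section is occupied by the proof of the following theorem.  The
argument of proposition~\ref{prop-upper}, applied over $\Z_2$, shows
that its exponent cannot be improved when $p=2$.

\begin{theorem}
\label{thm-local}
For every $0<\eps<1$ there is an $r$ such that, for all large $n$,
every open subgroup $K\sset\SL_n(\calO)$ of index at most
$p^{(1-\eps)n^2}$ contains an element of order $p$ and rank at most
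$r$.
\end{theorem}

Lemma~\ref{lem-fixed} provides many unipotent elements of $K$ of
bounded rank.  We will choose some of them whose images satisfy certain
linear relations but are otherwise in general position.  The closed
group they generate will contain an element acting as $\zeta$ on the
sum of these images.

Fix an integer $d\geq4/\eps$ and set $D=d+1$.  ``Bounded'' and $O(1)$
refer to constants depending only on $p$ and $\eps$, and $n$ is always
large in terms of these.  We write $\mu$ for Haar probability measure.

Let $x\colon E\to V$ be a linear map, with $E$ free of rank at most
$d$.  We define a closed additive group
\[
\Lambda(x)=\{\phi\in\Hom(V,E):\phi x=0\hbox{ and }1+x\phi\in K\}.
\]
Its annihilator under the pairing $\psi(\tr\phi w)$ is a subgroup
$\Lambda(x)^\perp$ of $\Hom(E,V\otimes F/\calO)$.  If $Y$ is a rank $D$
direct summand of $V$ containing $x(E)$, let $\delta(x,Y)$ be the
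measure of $\Lambda(x)\cap\Hom(V/Y,E)$ in $\Hom(V/Y,E)$.  It has the
form $p^{-j}$ with $0\leq j\leq n^2$.  Let $\delta(x)$ be its maximum
over all $Y$.  This is an upper semicontinuous function of $x$, and we
write $\Delta_e$ for its integral over $\Hom(\calO^e,V)$.

We apply lemma~\ref{lem-fixed} to the permutation representation on the
cosets of $K$.  Here $\dim\rho^Z/\dim\rho$ is the average over
$g\in\SL_n(\calO)$ of the measure of $K\cap gZg^{-1}$ in $gZg^{-1}$.
This measure is $\delta(x,Y)$, where $x$ consists of the first $d$
columns of $g$ and $Y$ is spanned by the first $D$.  Such $x$ make up
at least half of $\Hom(\calO^d,V)$, so
\[
\Delta_d\geq p^{-n-2(1-\eps)(d+1)n-O(1)}>p^{-(2-\eps)dn}.
\]
Choose $e\leq d$ to maximize $p^{(2-\eps)en}\Delta_e$.  Since
$\Delta_0=1$ we have $e\geq1$, and
\begin{equation}
\label{eq-stable}
\Delta_{e-s}\leq p^{(2-\eps)sn}\Delta_e\quad(1\leq s\leq e),
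\qquad\hbox{hence}\quad\Delta_e\geq p^{-2dn}.
\end{equation}

Set $X=\Hom(\calO^e,V)$ and $J=2d+1$.  Let $\calC$ be the group of
$e\times e$ matrices over $F/\calO$ that are killed by $p^J$; its order
is bounded.  We call $C\in\calC$ {\it forbidden} if it has additive
order exactly $p^J$, or if $\pi\tr C\neq0$ in $F/\calO$.

\begin{lemma}
\label{lem-A}
There is a Borel set $A\sset X$ with $\mu(A)\geq p^{-3dn}$ such that
\[
\mu\{x\in A:xC+w\in\Lambda(y)^\perp\}\leq p^{-\eps n/2}\mu(A)
\]
for all $y\in A$, all $w\in X\otimes F/\calO$ and all forbidden $C$.
\end{lemma}

\begin{proof}
For each $C\in\calC$ with $\pi\tr C\neq0$ we fix a lift to a matrix
over $F$.  Its trace has absolute value at least $p^2$, so one of its
eigenvalues does too.  The generalized eigenspaces for the eigenvalues
of absolute value less than $p^2$ span a proper subspace defined over
$F$.  Let $E_C$ be its intersection with $\calO^e$.  We partition $X$
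according to the values of $\delta(x)$ and all the $\delta(x|_{E_C})$.
There are $n^{O(1)}$ parts, so one of them, $A$, satisfies
\begin{equation}
\label{eq-A}
\delta(y)\mu(A)\geq n^{-O(1)}\Delta_e\qquad(y\in A).
\end{equation}
With \eqref{eq-stable} this gives the bound on $\mu(A)$.

Given $y\in A$, choose $Y$ with $\delta(y,Y)=\delta(y)$.  Let $\calY$
be the annihilator of $\Lambda(y)\cap\Hom(V/Y,\calO^e)$ in
$\Hom(\calO^e,(V/Y)\otimes F/\calO)$.  It has order $1/\delta(y)$.  It
suffices to bound the measure $\beta$ of the set of $x\in A$ for which
$xC+w$, taken modulo $Y$, lies in $\calY$.

If $C$ has order $p^J$, then the homomorphism $x\mapsto xC$ mod~$Y$
takes at least $p^{J(n-D)}$ values.  So
$\beta\leq p^{-J(n-D)}/\delta(y)\leq n^{O(1)}p^{-n}\mu(A)$, by
\eqref{eq-stable} and \eqref{eq-A}.

Otherwise, write $E=E_C$ and let $s\geq1$ be its corank.  In a basis
adapted to $E$ we have
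\[
x=(x',z),\qquad
C=\begin{pmatrix}C_1&C_2\\0&C_3\end{pmatrix},\qquad
xC=(x'C_1,\ x'C_2+zC_3),
\]
where $x'=x|_E$ and $|\det C_3|\geq p^{2s}$.  Since $x$ and $y$ both
lie in $A$ we have $\delta(x')=\delta(y|_E)$.  By Markov's inequality
this confines $x'$ to a set of measure at most
$\Delta_{e-s}/\delta(y|_E)$.

Now fix $x'$, and hence the restriction of $xC+w$ to $E$.  By duality,
the restrictions to $E$ of the elements of $\calY$ form a group of
order $1/\delta(y|_E,Y)$.  So at most $\delta(y|_E)/\delta(y)$ elements
of $\calY$ have any given restriction.  Each of them determines $zC_3$
in $\Hom(\calO^s,(V/Y)\otimes F/\calO)$, which confines $z$ to a set of
measure at most $|\det C_3|^{-(n-D)}$.  Multiplying these three bounds
and using \eqref{eq-stable} and \eqref{eq-A} gives
\[
\beta\leq p^{-2s(n-D)}\Delta_{e-s}/\delta(y)
\leq n^{O(1)}p^{-\eps sn}\mu(A).\qedhere
\]
\end{proof}

Next we impose the linear relations.  Let $S$ be an index set divided
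into parts $S_0,\dots,S_p$, each of size $k$.  For $i\in S$, we call a
tuple $(C_j)\in\calC^S$ {\it $i$-reduced} if $C_i=0$ and at least
$k/|\calC|$ of its entries vanish in each part not containing $i$.

\begin{lemma}
\label{lem-tuple}
For some bounded multiple $k$ of $p$ there are nonzero $x_j\in X$,
$j\in S$, with the following properties.  The sum $\sum_{j\in S_t}x_j$
is independent of $t$.  And if $(C_j)$ is $i$-reduced and
$\sum_jx_jC_j\in\Lambda(x_i)^\perp$, then no $C_j$ is forbidden.
\end{lemma}

\begin{proof}
Let $f_a$ be the probability density of a sum of $a$ independent
uniform elements of $A$, and let $M_a$ be its supremum.  Then $M_a$ is
nonincreasing and $1\leq M_a\leq p^{3dn}$.  Consider the sequence of
values $a=p(2|\calC|)^h$, $h\geq0$.  One of its first $12dp/\eps+1$
terms must satisfy
\[
M_a\leq p^{\eps n/(4p)}M_{2k},\qquad\hbox{where }k=|\calC|a.
\]
On the subgroup of $X^S$ where the $p+1$ sums agree, take the
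probability measure with density proportional to $\prod_jf_1(x_j)$.
By the Jensen and Cauchy--Schwarz inequalities, the normalizing constant
is
\[
\int f_k^{p+1}\geq\Bigl(\int f_k^2\Bigr)^p\geq M_{2k}^p.
\]

Fix $i$ and an $i$-reduced tuple with a forbidden entry $C_l$.  In each
of the $p$ parts not containing $i$, integrate out $a$ of the variables
$x_j$ for which $C_j=0$.  Each part contributes a value of $f_a$.  So
the joint distribution of the remaining variables is at most
$(M_a/M_{2k})^p\leq p^{\eps n/4}$ times that of independent uniform
elements of $A$.  We fix all of them except $x_l$ and apply
lemma~\ref{lem-A}.  It shows that $\sum x_jC_j\in\Lambda(x_i)^\perp$
with probability at most $p^{-\eps n/4}$.  There are boundedly many
such events, so with positive probability none of them occurs.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-local}]
Let $W_0$ be the $\calO$-module with generators $v_j$, $j\in S$,
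subject to the relations that $\sum_{j\in S_t}v_j$ is independent of
$t$.  It is free, of rank $(p+1)k-p$, which is divisible by $p$.
Sending $v_j$ to the element $x_j$ of lemma~\ref{lem-tuple} defines a
linear map $\tau\colon W_0\to X$.

We claim that for each $i$, and each linear form $\alpha$ on $W_0$ with
$\alpha(v_i)=0$, there is a $\phi\in\Lambda(x_i)$ such that
\begin{equation}
\label{eq-gram}
\phi x_j=\pi\alpha(v_j)\cdot1_e\qquad\hbox{for all }j\in S.
\end{equation}
By Pontryagin duality we must show that
$\psi\bigl(\pi\sum_j\alpha(v_j)\tr C_j\bigr)=1$ for every tuple of
matrices $C_j$ over $F/\calO$ with $\sum x_jC_j\in\Lambda(x_i)^\perp$.
Neither condition is affected by changing $C_i$, or by adding a matrix
to all the entries in one part and subtracting it from all those in
another.  These changes form a divisible group, and we consider the
tuples modulo it.  A class killed by $p^J$ has a representative in
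$\calC^S$.  It even has an $i$-reduced one, since we may subtract the
most frequent entry from each part not containing $i$.  If the class
satisfies $\sum x_jC_j\in\Lambda(x_i)^\perp$, this representative has
no forbidden entry.  In particular the class does not have order $p^J$.
The classes satisfying the condition form a $p$-primary torsion group,
so it follows that all of them are killed by $p^J$.  Hence each has a
representative with $\pi\tr C_j=0$ for all $j$, proving the claim.

Let $W\sset V$ be the sum of the images of the $x_j$.  Let $H$ be the
set of $h\in\SL(W_0)$ for which there exists $g\in K$ with
$(g-1)V\sset W$ and $g\tau(v)=\tau(hv)$ for all $v\in W_0$.  It is a
subgroup, and is closed because $K$ is compact.  Taking $g=1+x_i\phi$
with $\phi$ as in \eqref{eq-gram} shows that $H$ contains all the
transvections $1+\pi v_i\otimes\alpha$.

Modulo $\pi$, an endomorphism that is orthogonal to all the
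$v_i\otimes\alpha$ under the trace form has every $v_i$ as an
eigenvector.  Applying it to the relation between two parts shows that
the eigenvalues are equal, so it is a scalar.  Therefore the
$v_i\otimes\alpha$ span $\mathfrak{sl}(W_0/\pi W_0)$.  This Lie algebra
is perfect, so commutators of our transvections fill out every layer of
the congruence filtration.  Thus $H$ contains every element of
$\SL(W_0)$ that is trivial mod~$\pi$.  The scalar $\zeta$ is one of
these, because $p$ divides the rank of $W_0$.  A corresponding $g\in K$
acts as $\zeta$ on $W\neq0$ and satisfies $(g-\zeta)(g-1)=0$.  So it
has order $p$, and its rank is at most $d(p+1)k$.
\end{proof}

\section{The lower bound}
\label{sec-lower}

\noindent
We can now combine the information from the various primes.

\begin{theorem}
\label{thm-main}
Let $0<\eps<1$ and let $n$ be sufficiently large.  Then every
torsion-free subgroup $\Gamma$ of $\SL_n(\Z)$ has index greater than
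$3^{(5/8-\eps)n^2}$.  If $\Gamma$ has level prime to $3$, then its
index is greater than $2^{(1-\eps)n^2}$.
\end{theorem}

\begin{proof}
Since $3^{5/8}<2$, we may suppose that the index $m$ is at most
$2^{(1-\eps)n^2}$.  We use the notation of
section~\ref{sec-background}.  By theorem~\ref{thm-local} and
lemma~\ref{lem-integral}, $K_2$ contains a conjugate of an involution
in $\SL_{2r}(\Z)$, with $r$ bounded.  As $\log_5m<0.44n^2$,
theorem~\ref{thm-blocks} shows that $K^6$ contains a conjugate of the
block $\SL_{2r}$.  By lemma~\ref{lem-global}, $K_3$ cannot contain one
too.  This proves the second assertion.  It also shows, by
theorem~\ref{thm-blocks}, that $K_3$ has index at least
$3^{n^2/2-O(n)}$ in $\SL_n(\Z_3)$.

Consequently the projection $P$ of $K$ to $\prod_{p\neq3}\SL_n(\Z_p)$
has index at most $2^{n^2}3^{-n^2/2+O(n)}<2^{0.208n^2}$.  By
theorem~\ref{thm-blocks}, $P$ contains a conjugate of a block $\SL_N$
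for which $n(n-N)/2$ and $N(n-N)$ are less than $0.21n^2$.  The first
inequality gives $N>n/2$, and then the second gives $N>2n/3$.

We claim that this block lies in $K^3$.  The group $P/K^3$ is a finite
quotient of the projection of $K$ to $\SL_n(\Z_3)$.  So for $p\neq3$
its Sylow $p$-subgroups have order less than $3^{3n}$, by
lemma~\ref{lem-sylow} below.  But a nontrivial finite quotient of
$\SL_N(\Z_p)$ has order divisible by $p^{N(N-1)/2}$, by
lemma~\ref{lem-layers}.  So the block has trivial image in $P/K^3$, as
claimed.  By lemma~\ref{lem-global}, $K_3$ therefore contains no
conjugate of a nontrivial torsion element of $\SL_N(\Z)$.

It follows that $K_3$ contains no subgroup $(\Z/2)^2$.  Indeed such a
subgroup could be diagonalized over $\Z_3$, and one of its three
involutions would have at most $2n/3$ eigenvalues equal to $-1$.  The
Sylow $2$-subgroups of $K_3$ and of its reduction mod~$3$ are
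isomorphic.  So lemma~\ref{lem-sylow} gives a pro-$3$ subgroup $K'$ of
index $3^{O(n)}$ in $K_3$.  Let $I$ be a Sylow pro-$3$ subgroup of
$\SL_n(\Z_3)$ containing it.  Then $[I:K']\leq3^{-n^2/2+O(n)}m$.

Finally, set $k=\lfloor n/2\rfloor$ and $\calO=\Z_3[\zeta_3]$, and embed
$\SL_k(\calO)$ in $\SL_n(\Z_3)$ by restriction of scalars.  After
conjugation, $I$ contains a Sylow pro-$3$ subgroup of $\SL_k(\calO)$,
which has index $3^{k^2/2+O(k)}$.  So the index of
$K_3\cap\SL_k(\calO)$ in $\SL_k(\calO)$ is at most
$3^{-3n^2/8+O(n)}m$.  By lemma~\ref{lem-integral} and what we proved
above, this subgroup has no element of order $3$ and bounded rank.
Theorem~\ref{thm-local} now gives
\[
3^{-3n^2/8+O(n)}m>3^{(1-\eps)k^2}.
\]
That is, $\log_3m>(\frac58-\frac\eps4)n^2-O(n)$.
\end{proof}

The gap between our bounds on $t(n)$ arises only in the last paragraph
of this proof, where we passed to a subgroup of half the dimension.  We
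still owe the following lemma.

\begin{lemma}
\label{lem-sylow}
For $p\neq3$, every $p$-subgroup of $\GL_n(\F_3)$ has order less than
$3^{3n}$.  If $H\sset\GL_n(\F_3)$ contains no $(\Z/2)^2$, then its
Sylow $3$-subgroups have index $3^{O(n)}$.
\end{lemma}

\begin{proof}
P\'alfy \cite{Palfy} and Wolf \cite{Wolf} proved that a completely
reducible solvable subgroup of $\GL_n(\F_3)$ has order less than
$3^{9n/4}$.  This implies the first claim.

Let $O$ be the largest normal subgroup of $H$ of odd order.  It is
solvable \cite{FT}.  It acts on the sum of its composition factors in
$\F_3^n$, with kernel a $3$-group and image of order less than
$3^{3n}$.  So it is enough to bound $|H/O|$.  The Sylow $2$-subgroups
of $H$ are cyclic or generalized quaternion.  In the first case $H/O$
is a $2$-group, by Burnside's transfer theorem.  In the second it has
center of order $2$ \cite{BS}, and the quotient by the center has
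dihedral Sylow $2$-subgroups and no nontrivial normal subgroup of odd
order.  By \cite{GW} this quotient is a $2$-group, or $A_7$, or lies
between $\PSL_2(\F_q)$ and its automorphism group for some odd $q$.  In
the last case $(q+1)/2<3^n$, since every element of $H$ has order less
than $3^n$.  So $|H/O|\leq3^{O(n)}$ in all cases.
\end{proof}

\section{The three-dimensional case}
\label{sec-three}

\noindent
When $n=3$ the group of proposition~\ref{prop-upper} has index $672$.
One can do better by using an element of order $7$.

\begin{theorem}
\label{thm-192}
The least index of a torsion-free subgroup of $\SL_3(\Z)$ is $192$.
\end{theorem}

The proof consists of the two lemmas below.  We identify $\F_2^3$ with
$\F_8$ and write $\sigma$ for the squaring map.  Every endomorphism of
$\F_2^3$ is uniquely of the form $a+b\sigma+c\sigma^2$ with
$a,b,c\in\F_8$, and has trace $\Tr a$.  Under conjugation by
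$\F_8^\times$, the subspaces $\F_8\sigma$ and $\F_8\sigma^2$ are
irreducible.

\begin{lemma}
$\SL_3(\Z)$ has a torsion-free subgroup of index $192$.
\end{lemma}

\begin{proof}
Let $M=\{a+b\sigma:\Tr a=0\}$, and lift $\F_8^\times$ to a subgroup of
order $7$ in $\SL_3(\Z/4)$.  This normalizes $1+2M$, and together they
generate a group of order $7\cdot2^5$.  Its preimage $\Gamma$ in
$\SL_3(\Z)$ has index $168\cdot2^8/(7\cdot2^5)=192$.

An element of prime order in $\SL_3(\Z)$ has order $2$ or $3$.  If
$\Gamma$ contained one of order $3$, it would be trivial mod~$4$, which
is impossible.  An involution in $\Gamma$ would be trivial mod~$2$,
hence of the form $1-2e$ with $e$ an integral projection onto a plane.
Modulo~$2$ we would have $e=a+b\sigma$, and the nonzero polynomial
$(1+a)z+bz^2$ would vanish at the four points of this plane.  That is
also impossible.
\end{proof}

\begin{lemma}
Every subgroup of $\SL_3(\Z)$ of index less than $192$ has torsion.
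\end{lemma}

\begin{proof}
Suppose $\Gamma$ is torsion-free, of index $m<192$.  The rotation group
of the cube acts freely on its cosets, so $m=24j$ with $j\leq7$.

First we show that $\Gamma$ maps onto $\SL_3(\F_p)$ for odd $p$, using
Mitchell's list of the maximal subgroups \cite{Mitchell}.  A proper
subgroup has index at least $p^2+p+1$, leaving only $p=3$, $5$, $7$
and~$11$.  The index of the image divides $m$, so its order is divisible
by $13$, $31$, $19$ and $19$ respectively.  The only maximal subgroups
with this property are the normalizers of Singer cycles, of order
$3(p^2+p+1)$.  Their index is $144$ for $p=3$, and exceeds $192$
otherwise.  So $\Gamma$ would be the full preimage of such a normalizer
in $\SL_3(\F_3)$.  This normalizer contains the Frobenius map of
$\F_{27}$, which is conjugate to a cyclic permutation matrix,
contradicting lemma~\ref{lem-global}.

Since $m<3^6$, Ribet's lemma and lemma~\ref{lem-layers} now show that
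$K$ projects onto $\prod_{p\neq2}\SL_3(\Z_p)$.  So $K^2$ is normal in
this product, and by lemma~\ref{lem-layers} it is the whole product.
Hence $K_2$ has index $m$, and contains no conjugate of a nontrivial
torsion element of $\SL_3(\Z)$.  The Sylow $3$-subgroups of
$\SL_3(\Z_2)$ have order~$3$, so the image of $K_2$ in $\SL_3(\F_2)$
has order prime to $3$.  It is therefore of order $7$ or a $2$-group.

In the first case we may suppose the image is $\F_8^\times$.  Then
$K_2$ meets the level~$2$ congruence subgroup in a subgroup of index at
most~$4$.  So in each layer $\mathfrak{sl}_3(\F_2)$ it defines an
$\F_8^\times$-stable subspace of codimension at most $2$, which must
contain $\F_8\sigma$ and $\F_8\sigma^2$.  The second layer also
contains the commutators $[b\sigma,\sigma^2]=b+b^4$, which are all the
elements of $\F_8$ of trace zero.  Hence this layer is full, and by
squaring so are the later ones.  That is, $K_2$ contains the level~$4$
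congruence subgroup.  But $\sigma+\sigma^2$ is a projection onto a
plane and lies in the first layer.  So $K_2$ contains a conjugate of
$\mathop{\rm diag}(-1,-1,1)$, a contradiction.

In the second case we may suppose $K_2$ lies in the group $I$ of
matrices that are upper triangular mod~$2$.  As $I$ has index $21$, we
get $m=168$ and $[I:K_2]=8$.  The action on cosets maps $I$ to a Sylow
$2$-subgroup $D_8\wr\Z/2$ of $S_8$, and the group $(\Z/2)^2$ of
diagonal sign matrices must act freely.  Let $I_j$ be the group of
elements of $I$ congruent to $1$ modulo the $j$th power of the radical
of the ring of matrices that are upper triangular mod~$2$.  For
distinct $a,b,c$ the matrix units satisfy
\[
[E_{ab},E_{bc}]=E_{ac},\quad[E_{ab},E_{ba}]=E_{aa}-E_{bb},\quad
[E_{aa}-E_{cc},E_{ab}]=E_{ab}.
\]
These show that $[I,I_j]$ maps onto $I_{j+1}/I_{j+2}$ for every
$j\geq1$.  So the $I_j$ form the closed lower central series of $I$.
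The sign matrices lie in $I_3$, so they map to the third term of the
lower central series of $D_8\wr\Z/2$.  That term lies in the product of
the centers of the two copies of $D_8$, namely
$\langle(12)(34),(56)(78)\rangle$.  This group of order~$4$ does not
act freely, a contradiction.
\end{proof}

\frenchspacing
\end{document}
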